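\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Ton}{\mathsf{T}_0^\mu}
\newcommand{\Tout}{\mathsf{T}_\mu^0}
\newcommand{\DF}{\mathbf{D}_F}
\newcommand{\lbr}{[\hspace{-1.5pt}[}
\newcommand{\rbr}{]\hspace{-1.5pt}]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rank}{rank}
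\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Demazure algebras and quantum tilting characters]{Formal affine Demazure algebras and characters of quantum tilting modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the characters of the indecomposable tilting modules for Lusztig's quantum group of any simple type, at any root of unity and over a field of any characteristic $p$. They are given by Bott-Samelson modules over the dual of the formal affine Demazure algebra of an affine root system and the multiplicative formal group law. If $p$ is good, the multiplicities are values of antispherical $p$-Kazhdan-Lusztig polynomials. This extends the character formulas of Soergel and of Riche-Williamson to quantum groups in positive characteristic.
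\end{abstract}

\section{Introduction}

Kostant and Kumar \cite{KK86,KK90} described the equivariant cohomology and $K$-theory of a Kac-Moody flag variety as duals of two algebras of divided difference operators. Up to completion, both are cases of the formal affine Demazure algebra $\DF$. This algebra was attached to a formal group law $F$ and a finite root system in \cite{HMSZ14,CZZ16}, and to any generalized Cartan matrix by Calm\`es, Zainoulline and Zhong in \cite{CZZ20}. For the additive law, the $\DF^*$-modules coming from Bott-Samelson varieties are behind many character formulas in Lie theory, beginning with \cite{So90}. One would like to know which characters are computed by other laws.

Consider Lusztig's quantum group over a field $k$ of characteristic $p\ge0$, at a root of unity $q\in k$, and let $\ell$ be the order of $q^2$. For $p=0$, Soergel \cite{So97,So98} expressed the characters of its indecomposable tilting modules through antispherical Kazhdan-Lusztig polynomials. His proof uses the Kazhdan-Lusztig equivalence and inherits its restrictions on $\ell$. For reductive algebraic groups, Riche and Williamson \cite{RW18} conjectured the same formula with $p$-Kazhdan-Lusztig polynomials. It was proved in \cite{AMRW19} for $p$ above the Coxeter number and in \cite{RW22} for all $p$. In the remaining \emph{mixed case}, where $p>0$ and $\ell>1$, such a formula has been known, as far as we are aware, only in type $A$; see Elias-Losev \cite{EL17}, and \cite{STWZ23} for $\mathfrak{sl}_2$.

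In this paper we show that the multiplicative law answers the question for all types, all $\ell$ and all $p$. Let $W$ and $W_\ell$ be the finite and the affine Weyl group. For $w\in W_\ell$ we take the top indecomposable summand of a multiplicative Bott-Samelson module, and we denote by $h_{y,w}$ its rank at $y\in W_\ell$. Our main result (Theorem~\ref{thm:main}) is the formula
\[
\big(T(w\cdot\mu):\Delta(y\cdot\mu)\big)=\sum_{u\in W}\det(u)\,h_{uy,w}
\]
for the multiplicity of a Weyl module in a tilting module. Here $\mu$ lies in the closed fundamental alcove for the dot action, and $w$ is the longest element taking $\mu$ to the given highest weight. If $p$ is zero or good, the right hand side is the value at $1$ of the antispherical $p$-Kazhdan-Lusztig polynomial (Corollary~\ref{cor:good}). For bad $p$ the formula holds as stated, but we do not compare it with the $p$-canonical basis.

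The key step is a structure theorem (Theorem~\ref{thm:structure}) for deformed Verma modules over the hybrid quantum group, which has divided powers on one side only. The factors of their Shapovalov determinant are exactly the elements $x_a=1-e^a$, for affine real roots $a$. This leads to a description of modules with a Verma flag by divisibility conditions, like the residue description of $\DF$ in \cite[\S4]{CZZ20}. The difficulty is to pass from primes of height one to the closed point, where $q$ is a root of unity in positive characteristic. We do this by showing that a Whittaker functional vanishes on no singular vector (Lemma~\ref{lem:key}). Translation functors then give the formula for large $\ell$. Since the divisibility conditions do not change when $\ell$ is multiplied by a large prime, the formula follows for every $\ell$.

Several ideas are taken from earlier work. The functor $\VV$ and the reduction to height one go back to \cite{So90,AJS94}, and the structure theorem is modelled on Fiebig's theorem for Kac-Moody algebras \cite{Fi08}. Our lattices are a form of Abe's bimodules \cite{Ab21}, which were applied to algebraic groups in \cite{BR22}; for $K$-theoretic versions see \cite{EE24}. The hybrid quantum group is due to Gaitsgory \cite{Ga21}, and Losev \cite{Lo23} and Situ \cite{Si23} related its category $\cO$ to the affine Hecke category in characteristic $0$. The link between quantum groups and the $K$-theory of affine flag varieties was proposed by Cautis and Kamnitzer \cite{CK18}.

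In Section~\ref{sec:prelim} we define the numbers $h_{y,w}$, and in Section~\ref{sec:add} we compare them with the additive case. Sections~\ref{sec:verma} and~\ref{sec:structure} lead to the structure theorem. Section~\ref{sec:transl} treats translation functors, and Section~\ref{sec:char} contains the character formula.

\section{Preliminaries}\label{sec:prelim}

\subsection{An affine root datum}
Let $\Phi$ be an irreducible reduced finite root system with simple roots $\al_1,\ldots,\al_r$, positive roots $\Phi_+$, Weyl group $W$, root lattice $Q$ and weight lattice $P$. We use the dominance order on $P$ and write $\rho$ for the half-sum of $\Phi_+$. The scalar product is normalized by $(\al,\al)=2d_\al$, with $d_\al=1$ for short roots.

Let $k$ be a field of characteristic $p\ge0$. We assume that it is algebraically closed, as this does not affect tilting characters. Fix a root of unity $q\in k$. Let $\ell$ and $\ell_\al$ be the orders of $q^2$ and $q^{2d_\al}$. The reflections
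\[
s_{\al,m}\colon\la\mapsto\la-(\pair{\la,\al^\vee}-m)\al,\qquad \al\in\Phi_+,\ m\in\ell_\al\Z,
\]
generate an affine Weyl group $W_\ell$. Its simple reflections correspond to the walls of the alcove $C=\{\la\mid 0<\pair{\la,\al^\vee}<\ell_\al\text{ for all }\al\in\Phi_+\}$. We set $w\cdot\la=w(\la+\rho)-\rho$. The letter $t$ always denotes a reflection in $W_\ell$, and $s$ a simple one.

Let $\Lambda=Q\oplus\Z\de$. For $t=s_{\al,m}$ put $a_t=\al+2d_\al m\de$, and let $t$ act on $\Lambda$ by
\[
t(\be+n\de)=\be+n\de-\pair{\be,\al^\vee}a_t .
\]
The vectors $\pm a_t$ are the real roots of an affine Cartan matrix $A$, and $w(a_t)=\pm a_{wtw^{-1}}$. If all $\ell_\al$ equal $\ell$, then $A$ is the transpose of the untwisted affine matrix of $\Phi^\vee$. Otherwise it is the untwisted affine matrix of $\Phi$. Each $a_t$ is unimodular, so $\Lambda$ is a Demazure lattice in the sense of \cite[\S2]{CZZ20}.

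Let $R=k$ if $p=0$. If $p>0$, let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$. Let $S=R\lbr\Lambda\rbr_{F_m}$ be the formal group algebra of the multiplicative law. It is the completion of $R[\Lambda]$ at the augmentation ideal, and $x_\la=1-e^\la$. It is a complete regular local ring, with maximal ideal $\fm$ and fraction field $\cK$. We write $x_t=x_{a_t}$. As $S/(x_t)=R\lbr\Lambda/\Z a_t\rbr_{F_m}$, the $x_t$ are pairwise non-associate prime elements. We have
\begin{equation}\label{eq:kappa}
f-t(f)\in x_tS\quad(f\in S),\qquad x_t+t(x_t)=x_t\,t(x_t).
\end{equation}
The letter $\fp$ always denotes a prime of $S$ of height one. A free $S$-module is the intersection of its localizations at these primes.

\subsection{Lattices}
Let $\Pi$ be a set on which $W_\ell$ acts. A \emph{lattice on $\Pi$} is a free $S$-module $B$ of finite rank with a decomposition $B_\cK=\bigoplus_{\pi\in\Pi}B^\pi$. Morphisms are $S$-linear maps respecting the decompositions. Let $e_\pi$ be the projection onto $B^\pi$. An enumeration $\pi_1,\pi_2,\ldots$ of a finite set containing the support of $B$ defines the filtration by the submodules $B\cap(B^{\pi_1}\oplus\cdots\oplus B^{\pi_j})$. We call the enumeration a \emph{flag} of $B$ if all successive quotients are free.

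Let $Z_\fp$ be the ring of functions $f\colon\Pi\to S_\fp$ such that $f(\pi)-f(t\pi)\in x_tS_\fp$ for all $\pi$ and $t$. Such a function acts on $B_\cK$ as $\sum f(\pi)e_\pi$.

\begin{defi}
A lattice $B$ is \emph{admissible} if $Z_\fp B_\fp\subseteq B_\fp$ for all $\fp$.
\end{defi}

Explicitly, if $\fp=(x_t)$, then $B_\fp$ must be preserved by all $x_te_\pi$ and by the projections onto the orbits $\{\pi,t\pi\}$. For the other $\fp$ it must be preserved by all $e_\pi$.

\begin{rem}
Let $\Pi=W_\ell$, and let $\DF$ be the algebra of \cite{CZZ20} for $A$, $\Lambda$ and $F=F_m$. It contains the elements $\de_w$ and $x_t^{-1}(1-\de_t)\de_w$. Hence each $f\in\DF^*$ gives a function $w\mapsto f(\de_w)$ lying in every $Z_\fp$, and admissible lattices are $\DF^*$-modules.
\end{rem}

\subsection{Bott-Samelson lattices}
Let $B$ be a lattice on $W_\ell$. For $b\in B_\cK$ and $f\in S$ put $bf=\sum_w w(f)e_wb$. We call $B$ \emph{stable} if $Bf\subseteq B$ for all $f$. By \eqref{eq:kappa}, admissible lattices are stable. For stable $B$ we define
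\[
B\star s=\{(b_0,b_1)\in B\oplus B\mid b_0-b_1\in Bx_s\},\qquad (B\star s)^w=B^w\oplus B^{ws}.
\]
As an $S$-module it is the direct sum of two copies of $B$, formed by the elements $(b,b)$ and $(0,bx_s)$. So the functor $-\star s$ is exact.

An \emph{$s$-pair} from $B$ to $B'$ consists of $\cK$-linear maps $\phi_0,\phi_1$ with $\phi_0(B^w)\subseteq B'^w$ and $\phi_1(B^w)\subseteq B'^{ws}$ for all $w$.

\begin{lem}\label{lem:adj}
Let $B$ and $B'$ be stable.
\begin{enumerate}
\item $B\star s$ is stable.
\item The formulas
\[
(b_0,b_1)\mapsto\phi_0(b_0)+\phi_1(b_1),\qquad b\mapsto(\phi_0(b)x_s,-\phi_1(b)x_s)
\]
identify both $\Hom(B\star s,B')$ and $\Hom(B,B'\star s)$ with the set of $s$-pairs such that $(\phi_0+\phi_1)(B)\subseteq B'$ and $\phi_0(B)x_s\subseteq B'$.
\item If $B$ and $B'$ are admissible, then so is $B\star s$, and the second inclusion in (2) follows from the first.
\end{enumerate}
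\end{lem}
\begin{proof}
We have $(b_0,b_1)f=(b_0f,b_1s(f))$, which gives (1). Part (2) is immediate, since $B\star s$ is spanned by the elements $(b,b)$ and $(bx_s,0)$.

(3) Let $f\in Z_\fp$. Put $f'(w)=f(ws)$ and $g(w)=(f(w)-f(ws))/w(x_s)\in S_\fp$. Clearly $f'\in Z_\fp$, and we claim that $g\in Z_\fp$. Let $\fp=(x_t)$. If $tw\ne ws$, then $w(x_s)$ is a unit of $S_\fp$, and $f(w)$, $f(ws)$, $w(x_s)$ do not change modulo $x_t$ when $w$ is replaced by $tw$. If $tw=ws$, then $g(w)-g(ws)=f(w)-f(ws)$ by \eqref{eq:kappa}. This proves the claim. Now $f$ sends $(b_0,b_1)$ to $(fb_0,f'b_1)$, and
\[
fb_0-f'b_1=f(b_0-b_1)+(gb_1)x_s .
\]
So $B\star s$ is admissible.

Suppose that $\phi=\phi_0+\phi_1$ maps $B$ to $B'$. We localize at $\fp$. If $\fp$ is not of the form $(x_t)$, then $\phi_0=\sum e_w\phi e_w$ is integral. Let $\fp=(x_t)$, and let $e$ be the projection onto an orbit $\{w,tw\}$. If $tw\neq ws$, then $\phi_0e=e\phi e$ is integral. If $tw=ws$, put $x=w(x_s)$ and $x'=ws(x_s)$. On the image of $e$, the map $b\mapsto\phi_0(b)x_s$ equals
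\[
x(e_w\phi-\phi e_{ws})+(x+x')e_{ws}\phi e_{ws}.
\]
This is integral because $x+x'=xx'$.
\end{proof}

Let $S_w$ be the module $S$ placed in degree $w$. For a sequence $I=(s_1,\ldots,s_m)$ of simple reflections we set
\[
B(I)=S_1\star s_1\star\cdots\star s_m .
\]
This is an admissible lattice contained in $S^{2^m}$. The coordinates are indexed by the subsequences of $I$, and the degree of a coordinate is the product of its subsequence. It is the algebraic model for the completed equivariant $K$-theory of a Bott-Samelson variety.

The endomorphism ring of a lattice is finite over $S$, so the Krull-Schmidt theorem holds.

\begin{defi}\label{def:h}
Choose a reduced sequence $I_w$ for each $w\in W_\ell$. Let $B_w$ be the indecomposable summand of $B(I_w)$ with a nonzero component of degree $w$. We set
\[
h_{y,w}=\dim_\cK B_w^y,\qquad n_{y,w}=\sum_{u\in W}\det(u)\,h_{uy,w}.
\]
\end{defi}

\begin{lem}\label{lem:supp}
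We have $h_{w,w}=1$, and $h_{y,w}\ne0$ if and only if $y\le w$.
\end{lem}
\begin{proof}
The support of $B(I_w)$ is $\{y\le w\}$, and $w$ occurs once. By induction, all coordinates of an element of $B(I)$ are congruent modulo $\fm$. The projection of $(1,\ldots,1)$ to $B_w$ has coordinate $1$ in degree $w$, so all its coordinates are units.
\end{proof}

\begin{lem}\label{lem:flag}
Every enumeration which refines the Bruhat order is a flag of $B(I)$. In particular, $B(I)\cap B(I)^1$ is a direct summand of the $S$-module $B(I)$.
\end{lem}
\begin{proof}
For an admissible lattice it suffices to check one such enumeration. Indeed, any two are related by swaps of consecutive incomparable elements $y,w$. These do not differ by a reflection. So the subquotient supported on $\{y,w\}$, being free and admissible, is the direct sum of its two components.

Assume the claim for $B$. Choose an enumeration in which each coset $\{w<ws\}$ is consecutive, by refining the Bruhat order on the cosets. The corresponding subquotient of $B\star s$ is $N\star s$, where $N$ is a free admissible subquotient of $B$ supported on $\{w,ws\}$. The operators $n\mapsto e_w(nx_s)$ and $n\mapsto e_{ws}(nx_s)$ preserve $N$. Hence
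\[
0\to N\to N\star s\to N\to0,\qquad n\mapsto(e_w(nx_s),-e_{ws}(nx_s)),\quad (b_0,b_1)\mapsto e_{ws}b_0+e_wb_1,
\]
is exact. Its first term is the part of $N\star s$ of degree $w$.
\end{proof}

\subsection{Quantum groups and tilting modules}\label{ss:quantum}
We follow \cite{Lu93}, and put $v_i=v^{d_{\al_i}}$ and $\ell_i=\ell_{\al_i}$. Let $\ff$ be the $\Z[v^{\pm1}]$-form of Lusztig's algebra, generated by the divided powers $\theta_i^{(n)}$. The degree of a homogeneous $x\in\ff$ is denoted by $|x|\in Q$. There is a twisted coproduct $\mathbf r$ on $\ff$, and a symmetric $\Q(v)$-valued form $(x\mid y)$ with $(\theta_i\mid\theta_i)=(1-v_i^{-2})^{-1}$, for which $\mathbf r$ is adjoint to the product.

Let $\ff^*\subset\ff\otimes\Q(v)$ be the graded dual lattice of $\ff$. It is a subalgebra stable under $\mathbf r$. The PBW bases of $\ff$ are orthogonal, and their dual bases consist, up to powers of $v$, of ordered monomials in the rescaled root vectors $(1-v^{-2d_\al})\theta_\al$ \cite[38.2.3, 41.1.4]{Lu93}. Hence $\ff^*\subset\ff$, and $\ff^*$ is free, on the left and on the right, over the polynomial ring in
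\[
\varphi_i=(1-v_i^{-2})\theta_i .
\]

Let $\tilde q\in R$ be the lift of $q$ of the same order. We set
\[
\cA=R\lbr\Z\de\rbr_{F_m}\subset S,\qquad v=\tilde q\,e^\de\in\cA .
\]
Then $v$ is transcendental over $\Q$ and reduces to $q$. Let $\cF$ be the fraction field of $\cA$. We view $\cA$ and $\cF$ as $S$-algebras by $e^\be\mapsto1$ for $\be\in Q$. Observe that $1-e^\al v^{2d_\al m}$ equals $x_{s_{\al,m}}$ if $\ell_\al$ divides $m$, and is a unit of $S$ otherwise.

Let $U_\cA$ be Lusztig's quantum group over $\cA$. A \emph{$U_\cA$-module} will mean a $P$-graded module of type $1$ which is free of finite rank over $\cA$. For dominant $\nu$ we have the Weyl module $\Delta(\nu)$ and the dual Weyl module $\nabla(\nu)$. They are forms of the simple module $L(\nu)$ over $\cF$, whose character is denoted by $\chi(\nu)$. We extend $\chi$ to $P$ by $\chi(u\cdot\nu)=\det(u)\chi(\nu)$. A module is \emph{tilting} if it has filtrations of both kinds.

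We use the following standard facts. The first rests on \cite[27.3.3]{Lu93}, see \cite{Ka98}. The others hold because generalized $q$-Schur algebras are split quasi-hereditary, see \cite{Do03} and \cite[\S4]{Ro08}.
\begin{enumerate}
\item[(T1)] Tensor products, duals and summands of tilting modules are tilting.
\item[(T2)] A module $N$ with a dual Weyl filtration is tilting if and only if we have $\Ext^1(N,\nabla(\nu))=0$ for all dominant $\nu$.
\item[(T3)] The indecomposable tilting modules $T(\nu)$ are classified by their highest weight $\nu$, which has multiplicity one. Their reductions are the indecomposable tilting modules over $k$.
\end{enumerate}
By (T3), we may compute tilting characters over $\cA$.

Finally, an integrable module over Lusztig's form of quantum $\mathfrak{sl}_2$, over any base ring, has a symmetric set of weights \cite[5.2]{Lu93}. Writing $x^\pm$ for the raising and lowering operators given by $x\in\ff$, we obtain:
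\begin{enumerate}
\item[(I)] If a nonzero vector of weight $n$ in such a module is killed by all $\theta^{(j)+}$, $j>0$, then $n\ge0$ and the vector is killed by all $\theta^{(j)-}$, $j>n$.
\end{enumerate}

\section{Comparison with the additive law}\label{sec:add}
In this section we show that the numbers $h_{y,w}$ do not change under a suitable base change. In good characteristic this reduces them to the additive law.

\begin{lem}\label{lem:base}
Let $\bar S$ be a complete Noetherian local domain with an action of $W_\ell$. Let $\sigma\colon S\to\bar S$ be an equivariant local homomorphism inducing an isomorphism of residue fields. Assume that each $\sigma(x_s)$ is nonzero and divides $f-s(f)$ for all $f\in\bar S$. Define $\bar B(I)$ over $\bar S$ by means of the elements $\sigma(x_s)$. Then
\[
\End(B(I))\otimes_S\bar S\cong\End(\bar B(I)),
\]
and the lattices $\bar B(I_w)$ give the same numbers $h_{y,w}$.
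\end{lem}
\begin{proof}
Parts (1) and (2) of Lemma~\ref{lem:adj} hold over $\bar S$. By induction, $B(I)$ has a triangular basis whose diagonal entries are products of elements $w(x_s)$, and $\sigma$ takes it to a basis of $\bar B(I)$. So morphisms are block diagonal matrices over the localization $S'$ of $S$ at all $x_t$. We can apply $\sigma$ to them, and this commutes with the bijections of Lemma~\ref{lem:adj}(2).

These bijections identify $\End(B(I))$ with $B(J)\cap B(J)^1$, where $J$ is $I$ followed by its reverse. By Lemma~\ref{lem:flag}, the base change of this module is a direct summand of $\bar B(J)$. It is contained in $\bar B(J)\cap\bar B(J)^1$ and has the same rank, so the two are equal.

The two endomorphism rings thus have the same reduction to $k$, and a primitive idempotent remains primitive. The rank of each of its blocks is constant on the connected scheme $\operatorname{Spec}S'$.
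\end{proof}

Taking $\bar S=k\lbr Q\rbr_{F_m}$, with $\de\mapsto0$, we see that $h_{y,w}$ depends on $q$ only through the matrix $A$.

Let ${}^ph_{y,w}$ be the $p$-Kazhdan-Lusztig polynomials of $A$ \cite{JW17}. We need the following theorem of Abe \cite{Ab21,Ab24}. Take a realization of $A$ over $k$, not necessarily faithful, in which the simple roots and coroots are nonzero. Equip the Bott-Samelson bimodules over its symmetric algebra with their $W_\ell$-decompositions over the fraction field. Then their direct summands form a category equivalent to the diagrammatic Hecke category. In particular, the component of degree $y$ of the indecomposable graded object attached to $w$ has dimension ${}^ph_{y,w}(1)$.

\begin{prop}\label{prop:good}
If $p=0$ or $p$ is good for $\Phi$, then $h_{y,w}={}^ph_{y,w}(1)$.
\end{prop}
\begin{proof}
We construct a $W$-equivariant local homomorphism from $k\lbr Q\rbr_{F_m}$ to the completed symmetric algebra $\bar S$ of a realization, taking each $x_\al$ to a unit multiple of $\al$.

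In the classical types write $Q\subseteq\bigoplus\Z\epsilon_i$ as usual, and let $\bar S$ be the power series ring in variables $y_i$ corresponding to the $\epsilon_i$. In type $A$ send $e^{\epsilon_i}$ to $1+y_i$. In types $B$, $C$, $D$, where $p\ne2$, send it to $(1+y_i)/(1-y_i)$.

In the exceptional types, $\sum_{\al\in\Phi}(\la,\al)\al=c\la$ with $c\in\{24,36,60\}$, and $c$ is invertible in $k$. The equivariant linear map $\la\mapsto c^{-1}\sum_\al(\la,\al)x_\al$ is congruent to $\la\mapsto x_\la$ modulo terms of degree two. It therefore induces an isomorphism from the completed symmetric algebra of $Q\otimes k$ onto $k\lbr Q\rbr_{F_m}$. The image of a root $\al$ is anti-invariant under $s_\al$, so it is divisible by $x_\al$. The quotient is a unit, by comparison of linear terms. We take the inverse isomorphism.

Let $W_\ell$ act on $\bar S$ through $W$, and apply Lemma~\ref{lem:base}. The maps $b\otimes f\mapsto(bf,bs(f))$ identify $\bar B(I)$ with the completion of Abe's Bott-Samelson bimodule. An indecomposable graded object remains indecomposable after completion, since a finite-dimensional graded algebra with local degree zero part is local. The result now follows from Abe's theorem.
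\end{proof}

\section{Verma modules and divisibility by affine roots}\label{sec:verma}
We now introduce the deformed hybrid quantum group and describe its Verma modules at primes of height one.

Consider the $\cK$-algebra with orthogonal idempotents $1_\nu$, $\nu\in P$, generated by two copies $x^\pm$ of $\ff$, of degrees $\pm|x|$, with relations
\[
[\theta_i^+,\theta_j^-]1_\nu=\de_{ij}\,\frac{e^{\al_i}v^{(\al_i,\nu)}-v^{-(\al_i,\nu)}}{v_i-v_i^{-1}}\,1_\nu .
\]
After adjoining square roots of the $e^{\al_i}$ and rescaling the $\theta_i^-$, its modules become the modules over the usual quantum group whose weights lie in a generic coset of $P$. Let $\cU$ be the $S$-span of the elements
\[
x^-u^+1_\nu,\qquad x\in\ff^*,\ u\in\ff,\ \nu\in P .
\]
The commutation formula \cite[3.1.7]{Lu93} rewrites $u^+x^-$ in this order. Its coefficients are monomials times pairings of terms of the coproduct of $u$ with terms of the coproduct of $x$, and these pairings are integral. So $\cU$ is a subalgebra, and $\cU1_\nu\cong\ff^*\otimes\ff\otimes S$.

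All $\cU$-modules are assumed to be $P$-graded. A vector is \emph{singular} if it is killed by all $\theta_i^{(n)+}$, $n>0$. The Verma module $M(\mu)=\ff^*\otimes S\,m_\mu$ is the universal module generated by a singular vector $m_\mu$ of weight $\mu$.

Since $\ff^*\subset\ff$, every $U_\cA$-module $V$ is a $\cU$-module. Moreover, for a $\cU$-module $X$ the usual formulas
\[
\theta_i^+\mapsto\theta_i^+\otimes1+K_i\otimes\theta_i^+,\qquad\theta_i^-\mapsto\theta_i^-\otimes K_i^{-1}+1\otimes\theta_i^-
\]
make $V\otimes_\cA X$ a $\cU$-module; see \cite[3.1.5]{Lu93}. Here $K_i$ acts in weight $\nu$ by $v^{(\al_i,\nu)}$. For the appropriate dual $V^*$, the functor $V^*\otimes-$ is right adjoint to $V\otimes-$.

\begin{defi}
Let $\cO$ be the category of $\cU$-modules which are free over $\ff^*\otimes S$ with a finite homogeneous basis.
\end{defi}

As $S$ is local, $\cO$ is closed under direct summands and kernels of surjections. Listing the weights of a basis with higher weights first, we get a \emph{Verma flag}: a filtration whose quotients are direct sums of copies of one Verma module. By triangularity, a weight basis of $V$ tensored with $m_\mu$ is an $\ff^*$-basis of $V\otimes M(\mu)$. Hence $V\otimes-$ preserves $\cO$.

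Identify $M(\mu)$ with $\ff^*\otimes S$. By \cite[1.2.13, 3.1.6]{Lu93}, the transpose of $\theta_i^+$ with respect to $(\ \mid\ )$ is
\[
y\mapsto v_i^{-1}\big(e^{\al_i}v^{(\al_i,\mu-|y|)}\theta_iy-v^{-(\al_i,\mu)}y\theta_i\big).
\]
The two terms commute up to $v_i^2$. So the transpose of $\theta_i^{(n)+}$ is
\begin{equation}\label{eq:transpose}
y\mapsto\sum_{j=0}^n(-1)^jv^{c_j}\,e^{(n-j)\al_i}\,v^{(n-2j)(\al_i,\mu)}\;\theta_i^{(n-j)}\,y\,\theta_i^{(j)},
\end{equation}
where the integers $c_j$ depend on $i$, $n$ and $|y|$, but not on $\mu$.

\begin{lem}\label{lem:det}
Let $\nu\le\mu$. Up to a unit of $S$, the determinant of the Shapovalov pairing $\ff_{\mu-\nu}\times M(\mu)_\nu\to M(\mu)_\mu=S$, $(u,y)\mapsto u^+y$, is
\[
\prod_{t\,:\ t\cdot\mu<\mu}x_t^{\,\rank M(t\cdot\mu)_\nu}.
\]
\end{lem}
\begin{proof}
By the formula of De Concini and Kac \cite[1.9]{DCK90}, the determinant is
\[
\prod_{\al\in\Phi_+}\prod_{n>0}\big(1-e^\al v^{2d_\al(\pair{\mu+\rho,\al^\vee}-n)}\big)^{\rank M(\mu-n\al)_\nu}
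\]
times a monomial in the $e^{\pm\al_i/2}$ and an element of $\Q(v)^\times$. By \eqref{eq:transpose} it is a polynomial in the $e^{\al_i}$. Setting them equal to $0$ turns the pairing into the perfect pairing of $\ff$ with $\ff^*$, up to a signed power of $v$. So the extra factor is a unit of $\Z[v^{\pm1}]$. It remains to note that $\mu-n\al=s_{\al,m}\cdot\mu$ for $m=\pair{\mu+\rho,\al^\vee}-n$.
\end{proof}

\begin{lem}\label{lem:sing}
Let $\kappa$ be the residue field of $\fp$. Then $M(\mu)_\kappa$ has a nonzero singular vector of weight $\nu<\mu$ if and only if $\fp=(x_t)$ and $\nu=t\cdot\mu$ for some $t$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:det}, $M(\mu)_\kappa$ is simple unless $\fp=(x_t)$ and $t\cdot\mu<\mu$. In that case the radical of the pairing has highest weight $t\cdot\mu$, so it contains the simple module $M(t\cdot\mu)_\kappa$. The order of vanishing of the determinant shows that it is no larger. Every singular vector of weight below $\mu$ lies in the radical.
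\end{proof}

The weight space $M(\mu)_{\mu-n\al_i}$ has rank one. So in particular,
\begin{equation}\label{eq:simple}
\varphi_i^nm_\mu\text{ is singular modulo }x_t,\quad\text{if }t=s_{\al_i,m}\text{ and }t\cdot\mu=\mu-n\al_i<\mu .
\end{equation}

From now on $W_\ell$ acts on $P$ by the dot action.

\begin{prop}\label{prop:adm}
Let $X\in\cO$. Then $X_\cK=\bigoplus_{\nu\in P}X^\nu$, where $X^\nu$ is a direct sum of copies of the simple module $M(\nu)_\cK$. For this decomposition, $Z_\fp X_\fp\subseteq X_\fp$ for every $\fp$.
\end{prop}
\begin{proof}
Consider an extension of $M(\nu)$ by $M(\mu)$, over $\cK$ or over $S_\fp$, and let $y$ be a lift of $m_\nu$. Unless $\nu<\mu$, the vector $y$ is singular and the extension splits. Let $\nu<\mu$.

Over $\cK$ the Shapovalov pairing is nondegenerate. We can thus change $y$ so that it is killed by $\ff_{\mu-\nu}^+$. Then every $u^+y$ with $|u|>0$ lies in the radical, so $y$ is singular. This proves the first claim.

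Over $S_\fp$ write $y=y_0+\xi$, with $y_0$ singular and $\xi\in M(\mu)_\cK$. Then $u^+\xi$ is integral whenever $|u|>0$. If $\xi$ is integral, the extension splits. If not, a multiple of $\xi$ reduces to a nonzero singular vector modulo $\fp$. By Lemma~\ref{lem:sing} we then have $\fp=(x_t)$ and $\nu=t\cdot\mu$. In this case $x_t\xi$ is integral, because the determinant in weight $\nu$ has a simple zero.

By induction on the length of a Verma flag, $X_\fp$ is a direct sum of modules which involve either one Verma module or, if $\fp=(x_t)$, a pair $M(\mu)$, $M(t\cdot\mu)$ with $t\cdot\mu<\mu$. A summand of the second kind is an extension of copies of $M(t\cdot\mu)$ by copies of $M(\mu)$. We have just seen that $x_te_\mu$ maps its generators into $X_\fp$.
\end{proof}

It follows that every $X\in\cO$ is the direct sum of its \emph{blocks} $\pr_\mu X$, indexed by the orbits $W_\ell\cdot\mu$. We write $\cO_\mu=\pr_\mu\cO$. There are no nonzero morphisms between different blocks.

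Let $\Gamma\subset P$ be a finite union of sets $\{\nu\le\gamma\}$, and let $\nu\in\Gamma$. Let $P_\Gamma(\nu)$ be the quotient of $\cU1_\nu$ by the elements $x^-u^+1_\nu$ with $\nu+|u|\notin\Gamma$. It lies in $\cO$, and it represents the functor $X\mapsto X_\nu$ on modules with weights in $\Gamma$. So these modules are projective generators, and the block decomposition extends to all $\cU$-modules with weights in some $\Gamma$.

This applies to $U_\cA$-modules. Their blocks are again $U_\cA$-modules, since the projections commute with the quantum group over $\cF$. In particular, all Weyl factors of $T(\nu)$ have highest weights in $W_\ell\cdot\nu$.

\section{The structure theorem}\label{sec:structure}
In this section we identify $\cO$ with a category of admissible lattices. The functor which does this is a quantum Whittaker reduction (cf.\ \cite{Se99}), built from Feigin's homomorphism (see \cite{Be96}).

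For $\be=\sum n_i\al_i$ with $n_i\ge0$ put $g_\be=\theta_1^{(n_1)}\cdots\theta_r^{(n_r)}$. Since $\mathbf r(\theta_i^{(n)})=\sum_jv_i^{j(n-j)}\theta_i^{(j)}\otimes\theta_i^{(n-j)}$, there is a bilinear form $\omega\colon Q\times Q\to\Z$ such that
\[
\mathbf r(g_\be)=\sum_{\be'+\be''=\be}v^{\omega(\be',\be'')}g_{\be'}\otimes g_{\be''}.
\]
Hence the functional $\psi(x)=(x\mid g_{|x|})$ satisfies
\begin{equation}\label{eq:psi}
\psi(\ff^*)\subseteq\Z[v^{\pm1}],\qquad\psi(\varphi_i)=1,\qquad\psi(xx')=v^{\omega(|x|,|x'|)}\psi(x)\psi(x').
\end{equation}
Choose representatives for $P/Q$, including $0$. For $\nu\in P$ let $\bar\nu\in Q$ be the difference between $\nu$ and its representative.

\begin{defi}
For a $\cU$-module $X$, let $\VV(X)$ be the quotient of the $S$-module $X$ by the elements
\[
x^-y-v^{-\omega(|x|,\bar\nu)}\psi(x)\,y,\qquad x\in\ff^*\text{ homogeneous},\ y\in X_\nu .
\]
The class of $y$ is denoted by $[y]$.
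\end{defi}

By \eqref{eq:psi}, the classes of a homogeneous $\ff^*$-basis of $X\in\cO$ form a basis of $\VV(X)$. So $\VV$ is exact on $\cO$, and it commutes with base change. By Proposition~\ref{prop:adm}, $\VV(X)$ is an admissible lattice on $P$ with components $\VV(X^\nu)$.

\begin{lem}\label{lem:key}
Let $\xi\in\ff^*\otimes k$ be nonzero and homogeneous. If $\xi m_\mu$ is singular in $M(\mu)_k$, then $\psi(\xi)\ne0$.
\end{lem}
\begin{proof}
We use induction on the height of $\be=|\xi|$, the case $\be=0$ being trivial. Choose $i$ with $\pair{\be,\al_i^\vee}>0$. By \eqref{eq:transpose}, adding $\ell_i$ times the $i$-th fundamental weight to $\mu$ changes the operators $\theta_j^{(n)+}$ on $\ff^*\otimes k$ only by signs. We may therefore assume that
\[
1\le b\le\ell_i,\qquad\text{where }b=\pair{\mu+\rho,\al_i^\vee}.
\]
By \eqref{eq:simple}, right multiplication by $\varphi_i^b$ is a homomorphism $M(\mu-b\al_i)_\cA\to M(\mu)_\cA$. It is injective, and its cokernel $N$ is free over $\cA$. The operators $\theta_i^\pm$ are locally nilpotent on $N_\cF$.

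We claim that $N$ is preserved by all $\theta_i^{(n)-}$. In the ordinary Verma module of highest weight $0$, the operator $\theta_i^{(n)+}$ preserves $\ff$. So its transpose preserves $\ff^*$. By \eqref{eq:transpose}, this means that
\[
\theta_i^{(n)}x+\sum_{j=1}^n(-1)^jv^{c_j-c_0}\,\theta_i^{(n-j)}\,x\,\theta_i^{(j)}\in\ff^*\qquad\text{for all }x\in\ff^* .
\]
The terms with $j\ge b$ vanish in $N_\cF$. For $j<b$ we have $\theta_i^{(j)}\in\ff^*\otimes\cA$, because $\prod_{c=1}^j(1-v_i^{-2c})$ is a unit of $\cA$ when $j<\ell_i$. The claim follows by induction on $n$. Thus $N_k$ is an integrable module for Lusztig's form of the $i$-th quantum $\mathfrak{sl}_2$.

If $\xi m_\mu$ vanishes in $N_k$, then $\xi=\xi'\varphi_i^b$. Here $\xi'm_{\mu-b\al_i}$ is singular, and $\xi'$ has smaller height.

Otherwise put $a=b-\pair{\be,\al_i^\vee}$. Property (I) shows that $a\ge1$ and that $\varphi_i^a\xi m_\mu$ vanishes in $N_k$. So $\varphi_i^a\xi=\xi'\varphi_i^b$ for some $\xi'$, which is nonzero. The vector $\varphi_i^a\xi m_\mu$ is singular by \eqref{eq:simple}, applied to the weight $\mu-\be$. Hence $\xi'm_{\mu-b\al_i}$ is singular. As $a<b$, the height of $\xi'$ is again smaller.

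In both cases $\psi(\xi')\neq0$ by induction, and $\psi(\xi)\ne0$ by \eqref{eq:psi}.
\end{proof}

\begin{cor}\label{cor:split}
For $X\in\cO$ and $\nu\in P$ the map
\[
\partial\colon X_\nu\to\VV(X)\oplus\bigoplus_{i,\ n>0}X_{\nu+n\al_i},\qquad y\mapsto\big([y],(\theta_i^{(n)+}y)_{i,n}\big),
\]
is a split injection of free $S$-modules of finite rank.
\end{cor}
\begin{proof}
It suffices to prove injectivity modulo $\fm$. A nonzero singular vector of $X_k$ has a nonzero singular image in some Verma subquotient. Its class there is nonzero by Lemma~\ref{lem:key}. So its class in $\VV(X_k)$ is nonzero, by exactness.
\end{proof}

Let $\cV$ be the category of admissible lattices on $P$ which have a flag in which higher weights come first. If $X\in\cO$, then every such enumeration is a flag of $\VV(X)$, obtained by applying $\VV$ to a Verma flag.

\begin{theo}\label{thm:structure}
The functor $\VV\colon\cO\to\cV$ is an equivalence of $S$-linear categories. A morphism $f$ in $\cO$ is surjective if and only if $\VV(f)$ is surjective on all successive quotients of a common flag with higher weights first.
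\end{theo}
\begin{proof}
The last claim is the graded Nakayama lemma, since these quotients are the weight spaces of $X/\ff^*_{>0}X$.

Over $\cK$ the functor $\VV$ is an equivalence with $P$-graded vector spaces. So a morphism $\VV(X)\to\VV(Y)$ comes from a unique $f\colon X_\cK\to Y_\cK$. Let $y\in X_\nu$. By descending induction on $\nu$, the element $\partial(f(y))$ is integral. Hence $f(y)\in Y$ by Corollary~\ref{cor:split}. This proves that $\VV$ is fully faithful, and the same proof works over each $S_\fp$.

Let $B\in\cV$, and let $\nu$ be the last weight of its flag. Put $B'=B\cap\bigoplus_{\la\ne\nu}B^\la$. By induction, $B'=\VV(X')$. Lift a basis of $B/B'$ to elements $b_j\in B$, and put $\xi_j=b_j-e_\nu b_j$. Suppose that we have found $y_j\in(X'_\cK)_\nu$ such that $\partial(y_j)-(\xi_j,0)$ is integral. Then
\[
X=X'+\sum_j(\ff^*\otimes S)\,(y_j+m_\nu\otimes e_\nu b_j)\ \subset\ X'_\cK\oplus(M(\nu)\otimes B^\nu)
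\]
is an object of $\cO$, and $\VV(X)=B$.

The cokernel of $\partial$ is free, so it suffices to find $y_j$ over each $S_\fp$. We drop the index $j$. If $e_\nu b\in B_\fp$, we take $y=0$. Otherwise, by admissibility, $\fp=(x_t)$ and the weight $\la=t\cdot\nu\ne\nu$ lies in the support of $B$. As $\nu$ comes last, $\la>\nu$. Moreover,
\[
\xi-e_\la b\in B'_\fp,\qquad x_te_\la b\in B'_\fp .
\]
By full faithfulness there is $g\colon M(\la)_\fp\to X'_\fp$ with $[g(m_\la)]=x_te_\la b$. By Lemma~\ref{lem:sing} there is $\eta\in M(\la)_\fp$ of weight $\nu$ whose reduction modulo $x_t$ is nonzero and singular. By Corollary~\ref{cor:split} we can scale it so that $[\eta]=[m_\la]$. Then $y=x_t^{-1}g(\eta)$ has the required property.
\end{proof}

\section{Translation functors}\label{sec:transl}
The goal of this section is to show that $\VV$ turns wall-crossing functors into the operations $-\star s$. We assume that $\ell$ is \emph{large}, by which we mean that $\rho\in C$ and that the relative interior of each wall of $C$ contains a weight. We identify $W_\ell$ with $W_\ell\cdot0$.

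Let $\mu\in P$ with $\mu+\rho\in\bar C$, and let $W_\mu$ be its stabilizer. Let $V$ be the indecomposable tilting module whose highest weight is conjugate to $\mu$ under $W$. On the blocks of $0$ and of $\mu$, respectively, we define
\[
\Ton X=\pr_\mu(V\otimes X),\qquad\Tout Y=\pr_0(V^*\otimes Y).
\]
These functors are exact, they preserve $\cO$ and tilting modules, and $\Ton$ is left adjoint to $\Tout$.

\begin{lem}\label{lem:transl}
We have $\Ton M(w\cdot0)\cong M(w\cdot\mu)$. The Verma factors of $\Tout M(w\cdot\mu)$ are the $M(wx\cdot0)$, $x\in W_\mu$, each occurring once. The same rules describe the action on the characters $\chi(w\cdot0)$ and $\chi(w\cdot\mu)$.
\end{lem}
\begin{proof}
We follow \cite[II.7.7]{Ja03}. Since $\rho\in C$ and $\mu+\rho\in\bar C$, we have $|y\cdot\mu-w\cdot0|\ge|\mu|$, with equality exactly when $y\cdot\mu=w\cdot\mu$. In that case the difference lies in $W\mu$. On the other hand, all weights of $V$ have length at most $|\mu|$, and those in $W\mu$ have multiplicity one. The claim about characters follows from Brauer's formula $\chi(\la)\ch V=\sum_\eta(\rank V_\eta)\,\chi(\la+\eta)$.
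\end{proof}

Let $v_-\in V$ generate the lowest weight space, of weight $\eta$. For a module $X$ in the block of $0$, the map $y\mapsto v_-\otimes y$ commutes with $\ff^*$. Hence
\[
[y]\mapsto v^{-\omega(\nu,\bar\eta)}[\pr_\mu(v_-\otimes y)],\qquad y\in X_\nu,
\]
is a well-defined natural map $\tau_X\colon\VV(X)\to\VV(\Ton X)$. By naturality over $\cK$, it takes the component of degree $w$ to that of degree $w\cdot\mu$.

\begin{lem}\label{lem:tau}
The map $\tau_X$ is bijective for all $X\in\cO_0$.
\end{lem}
\begin{proof}
By exactness we may assume that $X=M(w\cdot0)$. Then $\tau_X$ is a map between free modules of rank one, and it suffices to show that its reduction $\tau_w$ to $k$ is nonzero.

Suppose first that $w\in W$ and $w(\mu)=\eta$. Then $M(w\cdot\mu)$ is the last quotient in the Verma flag of $V\otimes X$, and it is generated by the image of $v_-\otimes m_{w\cdot0}$. So $\tau_w\neq0$.

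Now let $w$ be arbitrary, and let $t=s_{\al_i,m}$ satisfy $tw\cdot0<w\cdot0$. By \eqref{eq:simple} there is an embedding $\iota\colon M(tw\cdot0)_k\to M(w\cdot0)_k$. Then $\Ton\iota$ is an embedding of Verma modules as well. By Lemma~\ref{lem:key}, both $\VV(\iota)$ and $\VV(\Ton\iota)$ are bijective. So $\tau_w\ne0$ if and only if $\tau_{tw}\ne0$. The reflections $s_{\al_i,m}$ generate $W_\ell$, and the lemma follows.
\end{proof}

For each simple reflection $s$ choose $\mu$ with $W_\mu=\{1,s\}$, and put $\Theta_s=\Tout\Ton$.

\begin{prop}\label{prop:wall}
For $X\in\cO_0$ there is a natural isomorphism of lattices
\[
\VV(\Theta_sX)\cong\VV(X)\star s .
\]
\end{prop}
\begin{proof}
Let $\varepsilon\colon\Ton\Theta_sX\to\Ton X$ be the counit, and put
\[
\gamma=\tau_X^{-1}\,\VV(\varepsilon)\,\tau_{\Theta_sX}\colon\VV(\Theta_sX)\to\VV(X).
\]
This map respects the decomposition by cosets $\{w,ws\}$, so $\gamma=\gamma_0+\gamma_1$ for an $s$-pair. By Lemma~\ref{lem:adj}, the formula $G(b)=(\gamma_0(b)x_s,-\gamma_1(b)x_s)$ defines a natural morphism $G\colon\VV(\Theta_sX)\to\VV(X)\star s$. Both sides are exact in $X$, so we may assume that $X=M(w\cdot0)$. Then both have rank two.

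The lattice $E=S_w\star s$ lies in $\cV$. So $E=\VV(Y)$ for some $Y\in\cO_0$, by Theorem~\ref{thm:structure}. Consider the map
\[
g\colon E\to S_w,\qquad(b_0,b_1)\mapsto(b_0-b_1)x_s^{-1}.
\]
By Lemma~\ref{lem:tau} and full faithfulness, $\tau_Xg\tau_Y^{-1}$ comes from a morphism $\Ton Y\to\Ton X$. Its adjoint $f\colon Y\to\Theta_sX$ satisfies $\gamma\circ\VV(f)=g$. Hence $G\circ\VV(f)$ is the identity of $E$. So $G$ is surjective, and therefore bijective.
\end{proof}

\begin{cor}\label{cor:BS}
For $I=(s_1,\ldots,s_m)$ we have $\VV(\Theta_{s_m}\cdots\Theta_{s_1}M(0))\cong B(I)$.
\end{cor}

\section{Characters of tilting modules}\label{sec:char}
In this section we prove the character formula, first for large $\ell$ and then in general.

Let $\mu+\rho\in\bar C$. As $0\in\bar C$, the length $|y(\mu+\rho)|$ weakly increases along the Bruhat order. On the other hand, $|\la+\rho|$ strictly increases along the dominance order on dominant weights. This gives the following observation.
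\begin{enumerate}
\item[(H)] Let $w\cdot\mu$ be dominant, and let $N$ be a tilting module whose character is a combination of the $\chi(y\cdot\mu)$, $y\le w$. Then the multiplicity of $T(w\cdot\mu)$ as a summand of $N$ equals $(N:\Delta(w\cdot\mu))$.
\end{enumerate}
Recall also that if $wC$ lies in the dominant chamber, then $w$ is the minimal element of $Ww$.

\begin{prop}\label{prop:regular}
If $\ell$ is large and $w\cdot0$ is dominant, then
\[
\ch T(w\cdot0)=\sum_{y\le w}h_{y,w}\,\chi(y\cdot0).
\]
\end{prop}
\begin{proof}
By Corollary~\ref{cor:BS} and Theorem~\ref{thm:structure}, we have $B_w=\VV(X)$ for an indecomposable summand $X$ of $V\otimes M(0)$, where $V$ is a tilting module. Let $e$ be the corresponding primitive idempotent.

The largest finite-dimensional quotient of $(V\otimes M(0))_\cF$ is $V_\cF$, and the image of $V\otimes M(0)$ in it is $V$. So we obtain a ring homomorphism
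\[
\zeta\colon\End_\cU(V\otimes M(0))\to\End_{U_\cA}(V).
\]
It is surjective, since $\zeta(f\otimes1)=f$. Hence $N=\zeta(e)V$ is a tilting module whose endomorphism ring is a quotient of the local ring $\End(X)$. So $N$ is zero or indecomposable.

The module $N_\cF$ is the largest finite-dimensional quotient of $X_\cF$. In the usual category $\cO$ of the quantum group over $\cF$ (see \cite{AM15}), the module $M(0)_\cF$ is projective, and so is $X_\cF$. Therefore $\dim\Hom(X_\cF,L)$ depends only on the character of $L$, and does so additively. For the dual Verma module of highest weight $y\cdot0$ this dimension is the Verma multiplicity $h_{y,w}$. By Weyl's character formula, for dominant $y\cdot0$ we obtain
\[
[N_\cF:L(y\cdot0)]=\dim\Hom(X_\cF,L(y\cdot0))=\sum_{u\in W}\det(u)\,h_{uy,w}.
\]
Thus $\ch N=\sum_yh_{y,w}\chi(y\cdot0)$. By Lemma~\ref{lem:supp} and the minimality of $w$ in $Ww$, the Weyl module $\Delta(w\cdot0)$ occurs once. Hence $N=T(w\cdot0)$ by (H).
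\end{proof}

\begin{prop}\label{prop:singular}
Let $\ell$ be large and $\mu+\rho\in\bar C$. Let $w$ be the longest element of $wW_\mu$, and assume that $\nu=w\cdot\mu$ is dominant. Then $\Tout T(\nu)\cong T(w\cdot0)$.
\end{prop}
\begin{proof}
We adapt \cite[E.11]{Ja03}. Put $c=|W_\mu|$. The set $\{y\le w\}$ is stable under right multiplication by $W_\mu$. The module $N_1=\Ton T(w\cdot0)$ has character $\sum_{y\le w}h_{y,w}\chi(y\cdot\mu)$. If $y\le w$ and $y\cdot\mu=u\cdot\nu$ with $u\in W$, then $uw\le w$, and so $u=1$. Therefore
\[
(N_1:\Delta(\nu))=\sum_{x\in W_\mu}h_{wx,w}\ge c
\]
by Lemma~\ref{lem:supp}. By (H), $T(\nu)^{\oplus c}$ is a summand of $N_1$.

It follows that $N_2=\Tout T(\nu)$ is a summand of $\Tout N_1$, whose character involves only the $\chi(y\cdot0)$ with $y\le w$. Since $\Delta(w\cdot0)$ occurs in $N_2$, we get $N_2=T(w\cdot0)\oplus N_3$ from (H). By Lemma~\ref{lem:transl}, $\Ton N_2$ has character $c\,\ch T(\nu)$. Comparing ranks with those of $N_1$, we find $\Ton N_3=0$. By adjunction $\Hom(N_3,N_2)=0$, so $N_3=0$.
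\end{proof}

We now drop the assumption that $\ell$ is large.

\begin{lem}\label{lem:ext}
Let $0\to N'\to N\to N''\to0$ be an exact sequence of modules over $\cU\otimes_S\cA$. If $N'$ and $N''$ are $U_\cA$-modules, then so is $N$.
\end{lem}
\begin{proof}
By complete reducibility, $N_\cF=N'_\cF\oplus N''_\cF$. So $N$ is the preimage of the graph of a map $\phi\colon N''\to N'_\cF/N'$. This map has weight $0$ and commutes with all $\theta_i^{(n)+}$. Applying (I) to the integrable module $\Hom_\cA(N'',N'_\cF/N')$, we see that it also commutes with all $\theta_i^{(n)-}$.
\end{proof}

Let $b\ne p$ be a prime not dividing $6\ell$. Choose $q'\in k$ with $q'^{\,b}=q$, whose order is $b$ times that of $q$. We mark the objects attached to $q'$ with a prime, so that $\ell'_\al=b\ell_\al$ and $C'=bC$. Setting $\de=b\de'$ identifies $S$ with $S'$ and $\cA$ with $\cA'$, because $b$ is invertible in $R$. The isomorphism $W_\ell\to W_{b\ell}$, $s_{\al,m}\mapsto s_{\al,bm}$, respects the action on $S$ and the elements $x_t$. In particular, $h'_{y,w}=h_{y,w}$.

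For $\nu\in P$ put $\nu'=b(\nu+\rho)-\rho$. This is an equivariant bijection from each orbit $W_\ell\cdot\nu$ onto $W_{b\ell}\cdot\nu'$. It preserves the dominance order and the subset of dominant weights.

\begin{prop}\label{prop:dilation}
For dominant $\nu$ and $\la\in W_\ell\cdot\nu$ we have
\[
(T(\nu):\Delta(\la))=(T'(\nu'):\Delta'(\la')).
\]
\end{prop}
\begin{proof}
The blocks of $\cV$ and $\cV'$ supported on the two orbits are the same category. By Theorem~\ref{thm:structure} we get an $S$-linear equivalence $\cO_\nu\simeq\cO'_{\nu'}$. It takes $M(\la)$ to $M'(\la')$ and preserves surjections, hence short exact sequences, in both directions.

Let $\mathcal C$ be the abelian category of all $\cU$-modules in the block of $\nu$ whose weights are $\le\nu$, and define $\mathcal C'$ similarly. The category $\mathcal C$ has a set of finitely generated projective generators in $\cO$. Its finitely generated projectives are precisely the objects of $\mathcal C\cap\cO$ with the lifting property for surjections in $\mathcal C\cap\cO$. So they correspond to those of $\mathcal C'$, and Morita theory gives an $S$-linear equivalence $\Psi\colon\mathcal C\to\mathcal C'$. Projective presentations can be chosen inside $\cO$, so $\Psi M(\la)\cong M'(\la')$. Also, $\Psi$ commutes with base change from $S$.

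Let $\la\le\nu$ be dominant and in the orbit. The module $L(\la)$ is the unique simple quotient of $M(\la)_\cF$ among modules over $\cF$. The module $\nabla(\la)$ consists of the $y\in L(\la)$ such that $u^+y\in\cA m_\la$ for all $u\in\ff$ of the appropriate degree. So it is the largest $\cU$-submodule $N\subset L(\la)$ for which every map $M(\la)\to N$ is an $\cA$-multiple of the canonical map to $L(\la)$. Hence
\[
\Psi L(\la)\cong L'(\la'),\qquad\Psi\nabla(\la)\cong\nabla'(\la').
\]

By Lemma~\ref{lem:ext}, $N=\Psi T(\nu)$ is a $U'_\cA$-module. It is indecomposable, and it has a dual Weyl filtration with the same multiplicities as $T(\nu)$. By the same lemma, extensions of $U_\cA$-modules may be computed over $\cU\otimes_S\cA$. So $\Ext^1(N,\nabla'(\la'))=0$ for the weights $\la$ above. For any other dominant highest weight this group vanishes too, since that weight is in another block or lies below no weight of $N$. By (T2), $N$ is tilting. Thus $N=T'(\nu')$.
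\end{proof}

Every dominant weight has the form $w\cdot\mu$, with $\mu+\rho\in\bar C$ and $w$ longest in $wW_\mu$. The following theorem therefore gives all tilting characters.

\begin{theo}\label{thm:main}
Let $q$ be any root of unity in a field $k$ of any characteristic. Let $\mu\in P$ with $\mu+\rho\in\bar C$. Let $w\in W_\ell$ be the longest element of $wW_\mu$, and assume that $w\cdot\mu$ is dominant. Then all Weyl factors of $T(w\cdot\mu)$ have highest weights in $W_\ell\cdot\mu$, and for dominant $y\cdot\mu$ we have
\[
\big(T(w\cdot\mu):\Delta(y\cdot\mu)\big)=n_{y,w}=\sum_{u\in W}\det(u)\,h_{uy,w}.
\]
\end{theo}
\begin{proof}
The first claim was proved at the end of Section~\ref{sec:verma}. The hyperplane spanned by a wall of $bC$ meets $P$ in a translate of a lattice of rank $r-1$ which does not depend on $b$. So $b\ell$ is large for all sufficiently large $b$. By Proposition~\ref{prop:dilation} we may thus assume that $\ell$ is large.

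If $y\cdot\mu$ is dominant, then so are all $yx\cdot0$, $x\in W_\mu$. Lemma~\ref{lem:transl} and Proposition~\ref{prop:singular} give
\[
(T(w\cdot\mu):\Delta(y\cdot\mu))=(T(w\cdot0):\Delta(y\cdot0)).
\]
The right hand side is $n_{y,w}$ by Proposition~\ref{prop:regular}.
\end{proof}

The antispherical $p$-Kazhdan-Lusztig polynomials ${}^pn_{y,w}$ of \cite{RW18} satisfy ${}^pn_{y,w}(1)=\sum_{u\in W}\det(u)\,{}^ph_{uy,w}(1)$. From Proposition~\ref{prop:good} we obtain

\begin{cor}\label{cor:good}
If $p=0$ or $p$ is good for $\Phi$, then in the notation of Theorem~\ref{thm:main}
\[
\big(T(w\cdot\mu):\Delta(y\cdot\mu)\big)={}^pn_{y,w}(1).
\]
In particular, Soergel's formula in characteristic $0$ holds at every root of unity.
\end{cor}

\begin{example}
Let $\Phi=A_1$ and $\ell\ge2$. Let $s_0$ be the affine and $s_1$ the finite simple reflection, and take $w=s_0s_1s_0$, so that $w\cdot0=4\ell-2$. The off-diagonal entries of $A$ equal $-2$. So the $p$-canonical basis element of $w$ is the Kazhdan-Lusztig element if $p\ne2$, and the sum of those of $w$ and $s_0$ if $p=2$. We obtain
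\[
\ch T(4\ell-2)=\begin{cases}\chi(4\ell-2)+\chi(2\ell)&\text{if }p\ne2,\\ \chi(4\ell-2)+\chi(2\ell)+\chi(2\ell-2)+\chi(0)&\text{if }p=2,\end{cases}
\]
in agreement with \cite{STWZ23}.
\end{example}

\begin{rem}
If all $\ell_\al$ equal $\ell$, then $A$ is the transpose of the Cartan matrix used for algebraic groups in \cite{RW18,RW22}. In good characteristic the two matrices give the same polynomials, as one sees by rescaling the roots by the $d_\al$. In bad characteristic we do not know whether the multiplicative law in Theorem~\ref{thm:main} can be replaced by the additive one.
\end{rem}

\begin{thebibliography}{AMRW19}

\bibitem[Ab21]{Ab21} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. 157 (2021).

\bibitem[Ab24]{Ab24} N.~Abe, \emph{A homomorphism between Bott-Samelson bimodules}, Nagoya Math. J. 256 (2024).

\bibitem[AMRW19]{AMRW19} P.~Achar, S.~Makisumi, S.~Riche, G.~Williamson, \emph{Koszul duality for Kac-Moody groups and characters of tilting modules}, J. Amer. Math. Soc. 32 (2019).

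\bibitem[AJS94]{AJS94} H.~H.~Andersen, J.~C.~Jantzen, W.~Soergel, \emph{Representations of quantum groups at a $p$-th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AM15]{AM15} H.~H.~Andersen, V.~Mazorchuk, \emph{Category $\mathcal O$ for quantum groups}, J. Eur. Math. Soc. 17 (2015).

\bibitem[Be96]{Be96} A.~Berenstein, \emph{Group-like elements in quantum groups, and Feigin's conjecture}, preprint, 1996.

\bibitem[BR22]{BR22} R.~Bezrukavnikov, S.~Riche, \emph{Hecke action on the principal block of a semisimple algebraic group}, Compos. Math. 158 (2022).

\bibitem[CZZ16]{CZZ16} B.~Calm\`es, K.~Zainoulline, C.~Zhong, \emph{A coproduct structure on the formal affine Demazure algebra}, Math. Z. 282 (2016).

\bibitem[CZZ20]{CZZ20} B.~Calm\`es, K.~Zainoulline, C.~Zhong, \emph{Formal affine Demazure and Hecke algebras of Kac-Moody root systems}, Algebr. Represent. Theory 23 (2020).

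\bibitem[CK18]{CK18} S.~Cautis, J.~Kamnitzer, \emph{Quantum $K$-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. 154 (2018).

\bibitem[DCK90]{DCK90} C.~De Concini, V.~Kac, \emph{Representations of quantum groups at roots of $1$}, Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[Do03]{Do03} S.~Doty, \emph{Presenting generalized $q$-Schur algebras}, Represent. Theory 7 (2003).

\bibitem[EE24]{EE24} J.~N.~Eberhardt, A.~Eteve, \emph{Universal Koszul duality for Kac-Moody groups}, preprint, 2024.

\bibitem[EL17]{EL17} B.~Elias, I.~Losev, \emph{Modular representation theory in type $A$ via Soergel bimodules}, preprint, 2017.

\bibitem[Fi08]{Fi08} P.~Fiebig, \emph{Sheaves on moment graphs and a generalization of Verma flags}, Adv. Math. 217 (2008).

\bibitem[Ga21]{Ga21} D.~Gaitsgory, \emph{A conjectural extension of the Kazhdan-Lusztig equivalence}, Publ. Res. Inst. Math. Sci. 57 (2021).

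\bibitem[HMSZ14]{HMSZ14} A.~Hoffnung, J.~Malag\'on-L\'opez, A.~Savage, K.~Zainoulline, \emph{Formal Hecke algebras and algebraic oriented cohomology theories}, Selecta Math. 20 (2014).

\bibitem[Ja03]{Ja03} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[JW17]{JW17} L.~T.~Jensen, G.~Williamson, \emph{The $p$-canonical basis for Hecke algebras}, Contemp. Math. 683 (2017).

\bibitem[Ka98]{Ka98} M.~Kaneda, \emph{Based modules and good filtrations in algebraic groups}, Hiroshima Math. J. 28 (1998).

\bibitem[KK86]{KK86} B.~Kostant, S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac-Moody group $G$}, Adv. Math. 62 (1986).

\bibitem[KK90]{KK90} B.~Kostant, S.~Kumar, \emph{$T$-equivariant $K$-theory of generalized flag varieties}, J. Differential Geom. 32 (1990).

\bibitem[Lo23]{Lo23} I.~Losev, \emph{Quantum category $\mathcal O$ vs affine Hecke category}, preprint, 2023.

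\bibitem[Lu93]{Lu93} G.~Lusztig, \emph{Introduction to quantum groups}, Progr. Math. 110, Birkh\"auser, 1993.

\bibitem[RW18]{RW18} S.~Riche, G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque 397 (2018).

\bibitem[RW22]{RW22} S.~Riche, G.~Williamson, \emph{Smith-Treumann theory and the linkage principle}, Publ. Math. IH\'ES 136 (2022).

\bibitem[Ro08]{Ro08} R.~Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).

\bibitem[Se99]{Se99} A.~Sevostyanov, \emph{Regular nilpotent elements and quantum groups}, Comm. Math. Phys. 204 (1999).

\bibitem[Si23]{Si23} Q.~Situ, \emph{Category $\mathcal O$ for hybrid quantum groups and non-commutative Springer resolutions}, preprint, 2023.

\bibitem[So90]{So90} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).

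\bibitem[So97]{So97} W.~Soergel, \emph{Kazhdan-Lusztig polynomials and a combinatoric for tilting modules}, Represent. Theory 1 (1997).

\bibitem[So98]{So98} W.~Soergel, \emph{Character formulas for tilting modules over Kac-Moody algebras}, Represent. Theory 2 (1998).

\bibitem[STWZ23]{STWZ23} L.~Sutton, D.~Tubbenhauer, P.~Wedrich, J.~Zhu, \emph{$\mathrm{SL}_2$ tilting modules in the mixed case}, Selecta Math. 29 (2023).

\end{thebibliography}

\end{document}
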